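# The Kato square root problem for the generalized Stokes operator on domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haardt and Tolksdorf proved the Kato square root property for the Stokes operator with bounded measurable coefficients on $\mathbb R^d$. We prove it on bounded Lipschitz domains with no-slip, natural or mixed boundary conditions. With no-slip conditions we also prove it on all locally uniform domains that satisfy Hardy's inequality, and on all simply connected planar domains. We then show that a geometric hypothesis is necessary: in every dimension the property fails on some bounded domain, with no-slip conditions and a scalar viscosity arbitrarily close to $1$.

## 1. Introduction

### Setting

Let $d\ge2$ and let $\Omega\subsetneq\mathbb R^d$ be open. Put $\delta(x)=\operatorname{dist}(x,\partial\Omega)$ and $\Omega_t=\{x\in\Omega:\delta(x)<t\}$. We write $\|\cdot\|$ for the $L^2$ norm and $\|\cdot\|_E$ for the norm of $L^2(E)$.

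Let $V_0=V_0(\Omega)$ be the $H^1$-closure of the divergence-free fields in $C_c^\infty(\Omega;\mathbb C^d)$. Boundary conditions are encoded by a closed subspace $V$ with
$$V_0\subset V\subset\{u\in H^1(\Omega;\mathbb C^d):\operatorname{div}u=0\}.$$
The no-slip condition is $V=V_0$. Let $H$ be the closure of $V$ in $L^2$.

For $m\ge0$ and $\mu\in L^\infty(\Omega;\mathcal L(\mathbb C^{d\times d}))$ put
$$a(u,v)=\int_\Omega\mu\nabla u\cdot\overline{\nabla v}+m^2(u,v),\qquad \|u\|_{1,m}^2=\|\nabla u\|^2+m^2\|u\|^2 .$$
We assume that $\|\mu\|_\infty\le\Lambda$ and that, for some $\lambda\in(0,1]$,
$$\operatorname{Re}\int_\Omega\mu\nabla u\cdot\overline{\nabla u}\ge\lambda\|\nabla u\|^2\quad(u\in V_0),\qquad \operatorname{Re}a(u,u)\ge\lambda\|u\|_{1,m}^2\quad(u\in V).\tag{E}$$
If $V=V_0$, the second inequality follows from the first.

Let $A$ be the m-sectorial operator in $H$ associated with $a$ on $V$. Formally $Au=-\operatorname{div}(\mu\nabla u)+m^2u+\nabla p$. The *square root property* is
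$$D(A^{1/2})=V,\qquad \|A^{1/2}u\|\simeq\|u\|_{1,m}.\tag{K}$$
For $m=0$ this is the homogeneous estimate, and we read $1/m=\infty$.

### Previous results

For elliptic operators without the divergence constraint, (K) was proved on $\mathbb R^d$ in [AHLMT, AHMT]. It was extended to Lipschitz domains in [AT, AKM], and to rougher sets and further boundary conditions in [BEH, BR].

For the Stokes operator, (K) is classical when $a$ is symmetric [Ka, Ch. VI]. Regular coefficients on smooth domains are treated in [Pr]. For general bounded measurable coefficients the best result is the following.

**Theorem HT** (Haardt–Tolksdorf [HT, Theorem 1.2]). *Let $\mu$ be bounded on $\mathbb R^d$ and satisfy $\operatorname{Re}\int\mu\nabla u\cdot\overline{\nabla u}\ge\lambda\|\nabla u\|^2$ for all $u\in H^1(\mathbb R^d;\mathbb C^d)$. Then (K) holds on $\mathbb R^d$ with $m=0$ and constants depending only on $d,\lambda,\|\mu\|_\infty$.*

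The $L^p$ theory of these operators in [To, Ha] is also set on $\mathbb R^d$. To my knowledge, (K) was not known for this class of coefficients even on a ball or a half-space.

### New results

Call $\Omega$ *$(\varepsilon,\rho)$-uniform* if any $x,y\in\Omega$ with $|x-y|<\rho$ are joined by a unit-speed curve $\gamma:[0,L]\to\Omega$ with $L\le|x-y|/\varepsilon$ and $\delta(\gamma(\tau))\ge\varepsilon\min(\tau,L-\tau)$. Hardy's inequality is
$$\|u/\delta\|\le C_H\|u\|_{1,m}\qquad(u\in H_0^1(\Omega)).\tag{H}$$
For closed $D\subset\partial\Omega$, let $H^1_D$ be the closure in $H^1(\Omega;\mathbb C^d)$ of the restrictions of $C_c^\infty(\mathbb R^d\setminus D;\mathbb C^d)$.

**Theorem A.** *Assume (E). Then (K) holds in each of the following cases, with constants that depend on $\mu$ only through $\lambda$ and $\Lambda$.*

**(a)** *$V=V_0$, and $\Omega$ is $(\varepsilon,1/m)$-uniform and satisfies (H).*

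**(b)** *$V=V_0$, $m=0$, and $\Omega\subsetneq\mathbb R^2$ is either a simply connected domain or a bounded finitely connected domain. In the simply connected case the constants do not depend on $\Omega$.*

**(c)** *$\Omega$ is a bounded Lipschitz domain, $m=1$, and $V=\{u\in H^1_D:\operatorname{div}u=0\}$. Here either $D=\emptyset$, or $D$ is Ahlfors $(d-1)$-regular and satisfies the following for some $c\in(0,1)$: every ball of radius $r\le1$ centred on $\partial\Omega\setminus D$ contains a point $y\in\partial\Omega$ with $\operatorname{dist}(y,D)\ge cr$.*

With $m=0$, case (a) covers bounded Lipschitz and NTA domains, domains above Lipschitz graphs, and exterior Lipschitz domains for $d\ge3$. With $m>0$ it covers all uniformly Lipschitz domains, including layers, pipes and planar exterior domains. Case (b) assumes no boundary regularity. In all cases, coercivity is required only on divergence-free fields.

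**Theorem B.** *Let $d\ge2$ and $0<\epsilon\le1/2$. There are a bounded connected open set $\Omega\subset\mathbb R^d$, satisfying (H) with $m=0$, and a measurable scalar function $\mu:\Omega\to\mathbb C$ with $|\mu-1|\le\epsilon$, such that (K) fails for $V=V_0$ and $m=0$. In fact, neither of the spaces $D(A^{1/2})$ and $V_0$ contains the other.*

The failure is caused by incompressibility. On the same domain, all elliptic systems with Dirichlet conditions have the square root property (Remark 4.3).

Theorem A follows from a criterion that does not involve $\mu$. For $u\in V$ put
$$\beta_t(u)=\inf_{v\in V}\big(t^{-1}\|u-v\|+\|\nabla v\|_{\Omega_t}\big).$$
This is a seminorm in $u$, bounded by $\|u\|/t$. It is measurable in $t$, since $t\beta_t(u)$ is monotone.

**Theorem C.** *Let $\Omega$ and $V$ be as in the setting above, and assume (E). If*
$$\int_0^\infty\beta_t(u)^2\,\frac{dt}t\le C_*\|u\|_{1,m}^2\qquad(u\in V),\tag{BL}$$
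*then (K) holds with constants depending only on $d,\lambda,\Lambda,C_*$.*

We prove this by applying Theorem HT on Whitney balls and gluing the resulting resolvents. No pressure estimate or off-diagonal bound on $\Omega$ is needed. Bogovskiĭ corrections of cut-off fields are used as in [HT].

Theorem B realizes, by a network of pipes, the mechanism behind McIntosh's abstract counterexample [Mc], namely the unboundedness of triangular truncation.

## 2. Tools

Put $R_t=(1+t^2A)^{-1}$. We use the following known results.

**(F1)** [Hs, Theorems 7.1.7 and 7.3.1]. Let $A$ be m-accretive. Then $\|g(A)\|\le\sup_{\operatorname{Re}\zeta>0}|g(\zeta)|$ (von Neumann's inequality). Moreover, with absolute constants,
$$\|A^{1/2}u\|^2\simeq\int_0^\infty\|u-R_tu\|^2\,\frac{dt}{t^3}\qquad(u\in D(A^{1/2})).$$

**(F2)** [DRS, Theorem 5.2]; see also [ADM]. Let $G$ be a bounded John domain. There is a linear right inverse $\mathcal B_G$ of the divergence, from the mean-zero functions in $L^2(G)$ to $H^1_0(G;\mathbb C^d)$, with $\|\nabla\mathcal B_Gf\|\le C\|f\|$. The constant depends only on $d$ and the John constant, and $\mathcal B_G$ maps test functions to test fields. By density,
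$$g-\mathcal B_G\operatorname{div}g\in V_0(G)\qquad(g\in H^1_0(G;\mathbb C^d)).$$

**(F3)** [An, Le]. Suppose that the Hausdorff content satisfies $\mathcal H^{d-1}_\infty(B(x,r)\setminus\Omega)\ge cr^{d-1}$ for all $x\in\partial\Omega$ and $r>0$. Then the complement is uniformly fat, and (H) holds with $m=0$ and $C_H=C_H(c,d)$.

We also use a standard reduction [HT, §3]. Suppose that $\|A^{1/2}u\|\lesssim\|u\|_{1,m}$ on $D(A)$, and likewise for $A^*$. By density both bounds extend to $V$. For $u\in D(A)$ we then have
$$\lambda\|u\|_{1,m}^2\le|(A^{1/2}u,A^{*1/2}u)|\lesssim\|A^{1/2}u\|\,\|u\|_{1,m}.$$
Since $D(A)$ is a core for $A^{1/2}$, (K) follows. The adjoint coefficients also satisfy (E). So, by (F1), Theorem C reduces to
$$\int_0^\infty\|u-R_tu\|^2\,\frac{dt}{t^3}\lesssim\|u\|_{1,m}^2\qquad(u\in V).\tag{2.1}$$

Finally, write
$$a_t(u,\psi)=t^{-2}(u,\psi)+a(u,\psi),\qquad[\psi]_t=t^{-1}\|\psi\|+\|\nabla\psi\|.$$
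The resolvent equation and coercivity give, for $u,\psi\in V$,
$$a_t(u-R_tu,\psi)=a(u,\psi),\qquad [u]_t\le\frac2\lambda\sup_{0\ne\psi\in V}\frac{|a_t(u,\psi)|}{[\psi]_t}.\tag{2.2}$$

## 3. Proof of Theorem C

**Lemma 3.1.** *There is $\kappa=\kappa(d,\lambda,\Lambda)$ such that, for every ball $B\subset\Omega$, the coefficients*
$$\mu_BG=\mu G+\kappa(\operatorname{tr}G)I\ \text{ on }B,\qquad \mu_BG=\kappa G\ \text{ on }\mathbb R^d\setminus B$$
*satisfy the hypothesis of Theorem HT with constant $\lambda/2$.*

*Proof.* Let $u\in H^1(\mathbb R^d;\mathbb C^d)$ and $X^2=\|\nabla u\|_{\mathbb R^d\setminus B}^2+\|\operatorname{div}u\|_B^2$. Extension from the annulus $2B\setminus\overline B$ and Poincaré's inequality give $u_1\in H^1(B)$ with $u-u_1\in H_0^1(B)$ and $\|\nabla u_1\|_B\lesssim X$. Then
$$u_0=u-u_1-\mathcal B_B\operatorname{div}(u-u_1)$$
lies in $V_0(B)$, and $\|\nabla(u-u_0)\|_B\lesssim X$. By (E) for $u_0$ and Young's inequality,
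$$\operatorname{Re}\int_B\mu\nabla u\cdot\overline{\nabla u}\ge\tfrac\lambda2\|\nabla u\|_B^2-CX^2 .$$
The quadratic form of $\mu_B$ is this integral plus $\kappa X^2$. Take $\kappa=C+\lambda$. ∎

We now fix $u\in V$ and prove (2.1).

**Step 1: localization.** Take Whitney balls $B_i=B(x_i,r_i)$ with $r_i=\delta(x_i)/4$, whose doubles have bounded overlap. Take a partition of unity $0\le\phi_i\in C_c^\infty(B_i)$ on $\Omega$ with $|\nabla\phi_i|\lesssim1/r_i$. For divergence-free $g\in H^1(B_i)$ define
$$T_ig=\phi_ig-\mathcal B_{B_i}(\nabla\phi_i\cdot g)\in V_0(B_i),\qquad E_ig=\nabla T_ig-\phi_i\nabla g,$$
both extended by zero. By (F2) and Poincaré's inequality,
$$\|T_ig\|+r_i\|E_ig\|\lesssim\|g\|_{B_i}.\tag{3.1}$$

**Step 2: whole-space resolvents.** Put $e_i=\|\nabla u\|_{2B_i}$, so that $\sum e_i^2\lesssim\|\nabla u\|^2$. Let $c_i$ be the mean of $u$ over $2B_i$. Choose $\tilde\phi_i\in C_c^\infty(2B_i)$ equal to $1$ on $B_i$, with $|\nabla\tilde\phi_i|\lesssim1/r_i$. The field
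$$u_i=\tilde\phi_i(u-c_i)-\mathcal B_{2B_i\setminus\overline{B_i}}\big(\nabla\tilde\phi_i\cdot(u-c_i)\big)$$
lies in $H^1(\mathbb R^d)$ and is divergence-free. It equals $u-c_i$ on $B_i$, and $\|\nabla u_i\|\lesssim e_i$.

Let $A_i$ be the whole-space Stokes operator with coefficients $\mu_{B_i}$ and $m=0$. Put $y_{i,t}=u_i-(1+t^2A_i)^{-1}u_i$. Theorem HT, (F1) and (2.2) give
$$\int_0^\infty\|y_{i,t}\|^2\,\frac{dt}{t^3}\lesssim e_i^2,\qquad[y_{i,t}]_t\lesssim e_i .\tag{3.2}$$

On $B_i$ set $h_i=u-y_{i,t}$. Then $\|\nabla h_i\|_{B_i}\lesssim e_i$. On $B_i$ the coefficients $\mu_{B_i}$ and $\mu$ agree on trace-free matrices, so
$$\int_{B_i}\mu\nabla h_i\cdot\overline{\nabla\varphi}=t^{-2}(y_{i,t},\varphi)\qquad(\varphi\in V_0(B_i)).\tag{3.3}$$

Let $I_t=\{i:5r_i>t\}$, and put
$$Y_t^2=t^{-2}\sum_i\|y_{i,t}\|^2,\qquad Z_t^2=\sum_{i\in I_t}(t/r_i)^2e_i^2 .$$
By (3.2) and direct integration,
$$\int_0^\infty(Y_t^2+Z_t^2)\,\frac{dt}t\lesssim\|\nabla u\|^2.\tag{3.4}$$

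**Step 3: gluing.** Fix $t<1/m$ and $v\in V$, and define
$$z=v+\sum_{i\in I_t}T_i(h_i-v).$$
The series converges in $H^1$ by (3.1), (3.2) and bounded overlap. Hence $z\in V$. Since $h_i-v=(u-v)-y_{i,t}$, we have
$$t^{-1}\|u-z\|+\Big\|\sum_{i\in I_t}E_i(h_i-v)\Big\|\lesssim t^{-1}\|u-v\|+Y_t.\tag{3.5}$$

Let $\chi=\sum_{i\in I_t}\phi_i$. As $\delta<5r_i$ on $B_i$, we have $\chi=1$ on $\Omega\setminus\Omega_t$. Also
$$\nabla z=(1-\chi)\nabla v+\sum_{i\in I_t}E_i(h_i-v)+\sum_{i\in I_t}\phi_i\nabla h_i .$$
Let $\psi\in V$. Using $\phi_i\nabla\psi=\nabla T_i\psi-E_i\psi$ and (3.3), we get
$$\int\phi_i\,\mu\nabla h_i\cdot\overline{\nabla\psi}=t^{-2}(y_{i,t},T_i\psi)-\int_{B_i}\mu\nabla h_i\cdot\overline{E_i\psi}.$$
By (3.1), this is at most $C(t^{-2}\|y_{i,t}\|+e_i/r_i)\|\psi\|_{B_i}$ in modulus. The sum over $I_t$ is therefore at most $C(Y_t+Z_t)\,t^{-1}\|\psi\|$.

For the zeroth-order term, $mt<1$ gives
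$$m^2|(z,\psi)|\le\big(m^2t\|u\|+t^{-1}\|u-z\|\big)\,t^{-1}\|\psi\|.$$
Together with (3.5), these estimates yield
$$|a(z,\psi)|\lesssim\big(t^{-1}\|u-v\|+\|\nabla v\|_{\Omega_t}+Y_t+Z_t+m^2t\|u\|\big)[\psi]_t .$$
By (2.2), the expression in parentheses controls $t^{-1}\|z-R_tz\|$.

Now use $\|u-R_tu\|\le2\|u-z\|+\|z-R_tz\|$ and take the infimum over $v$:
$$t^{-1}\|u-R_tu\|\lesssim\beta_t(u)+Y_t+Z_t+m^2t\|u\|\qquad(t<1/m).$$
For $t\ge1/m$ use $\|u-R_tu\|\le2\|u\|$. Then (BL) and (3.4) give (2.1). ∎

## 4. Proof of Theorem A

We verify (BL). Since $\beta_t(u)\le\|u\|/t$, in cases (a) and (c) it suffices to integrate over $t<c_0/m$, for a small geometric constant $c_0$.

**Lemma 4.1.** *Let $\Omega$ be $(\varepsilon,\rho)$-uniform, and let $Q$ be a ball of radius less than $\varepsilon\rho/4$ that meets $\Omega$. There is a John domain $G$ with $\Omega\cap Q\subset G\subset\Omega\cap CQ$. Both $C$ and the John constant depend only on $\varepsilon$.*

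*Proof.* Let $S=\Omega\cap Q$, $s=\operatorname{diam}S$ and $\delta'=\min(\delta,s)$. Join two points of $S$ at distance at least $s/2$ by a uniform curve, and let $p$ be its midpoint. Then $\delta(p)\ge\varepsilon s/4$, and $|y-p|\le2s/\varepsilon<\rho$ for all $y\in S$.

Let $\gamma_y$ be a uniform curve from $y$ to $p$. Its length is at most $2s/\varepsilon^2$. On its second half we have $\delta\ge\varepsilon^2s/8$. Indeed, within arclength $\varepsilon s/8$ of $p$ this follows from the bound on $\delta(p)$, and elsewhere from uniformity. Hence $\delta'(\gamma_y(\tau))\ge c\tau$ for all $\tau$, with $c=\varepsilon^4/16$.

Let $G$ be the union of all balls $B(\gamma_y(\tau),\delta'(\gamma_y(\tau)))$ with $y\in S$. The two inclusions are clear. From a point of one of these balls, move straight to its centre and then along $\gamma_y$ to $p$. On the segment, the length travelled is at most the distance to $\partial G$. On reaching $\gamma_y(\tau)$, it is at most
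$$\delta'(\gamma_y(\tau))+2\tau\le(1+2/c)\operatorname{dist}(\gamma_y(\tau),\partial G),$$
because $\delta'$ is $1$-Lipschitz. This is the John condition. ∎

**Lemma 4.2.** *Let $W=H_0^1(\Omega;\mathbb C^d)$ in case (a) and $W=H^1_D$ in case (c). For $u\in V$, $v^0\in W$ and $t<c_0/m$,*
$$\beta_t(u)\lesssim t^{-1}\|u-v^0\|+\|\operatorname{div}v^0\|+\|\nabla v^0\|_{\Omega_t}.$$

*Proof.* Put $F=u-v^0$. Take a lattice partition of unity $\zeta_k\in C_c^\infty(Q_k)$, where the $Q_k$ are balls of radius $t$ and $|\nabla\zeta_k|\lesssim1/t$. For $Q_k$ meeting $\Omega$, let $G_k$ be the domain that Lemma 4.1 gives for $3Q_k$. This also applies in case (c), since bounded Lipschitz domains are uniform.

In case (a) we have $\zeta_kF\in H_0^1(G_k)$. The same holds in case (c) if $Q_k$ misses $\partial\Omega\setminus D$. For such $k$ put $w_k=\mathcal B_{G_k}\operatorname{div}(\zeta_kF)$.

For the remaining $k$ there is $y\in\partial\Omega$ with $B(y,ct)\subset3Q_k\setminus D$. Near $y$ the boundary is a Lipschitz graph. A standard bump of height one on $B(y,ct)$, multiplied by the vertical unit vector of this graph, has flux of size $\simeq t^{d-1}$ through $\partial\Omega$. After normalizing we obtain $\xi_k\in W$, supported in $3Q_k$, with
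$$\int_\Omega\operatorname{div}\xi_k=1,\qquad[\xi_k]_t\lesssim t^{-d/2}.$$
Put
$$s_k=\int_\Omega\operatorname{div}(\zeta_kF),\qquad w_k=s_k\xi_k+\mathcal B_{G_k}\operatorname{div}(\zeta_kF-s_k\xi_k),$$
and note that $|s_k|\lesssim t^{d/2}\|\operatorname{div}(\zeta_kF)\|$.

In all cases $\zeta_kF-w_k\in V$, the field $w_k$ is supported in $CQ_k$, and
$$[w_k]_t\lesssim t^{-1}\|F\|_{\Omega\cap Q_k}+\|\operatorname{div}F\|_{\Omega\cap Q_k}.$$
By bounded overlap, $w=\sum w_k$ satisfies $F-w\in V$ and $[w]_t\lesssim t^{-1}\|F\|+\|\operatorname{div}v^0\|$. Now take $v=u-(F-w)=v^0+w$ in the definition of $\beta_t(u)$. ∎

**Case (a).** Let $0\le\eta\le1$ be smooth, with $\eta=1$ on $\Omega_t$, $\eta=0$ on $\Omega\setminus\Omega_{2t}$ and $|\nabla\eta|\lesssim1/t$. Take $v^0=(1-\eta)u$. It vanishes on $\Omega_t$, and $\operatorname{div}v^0=-\nabla\eta\cdot u$. Lemma 4.2 gives $\beta_t(u)\lesssim t^{-1}\|u\|_{\Omega_{2t}}$. By Fubini's theorem,
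$$\int_0^\infty\|u\|^2_{\Omega_{Ct}}\,\frac{dt}{t^3}=\frac{C^2}2\|u/\delta\|^2.\tag{4.1}$$
So (BL) follows from (H).

**Case (b).** By density and Fatou's lemma we may assume that $u$ is a divergence-free test field. Write $u=\nabla^\perp\psi$ with $\psi\in C_c^\infty(\mathbb R^2)$.

Suppose that $\Omega$ is simply connected. Its complement in the Riemann sphere is connected and contains $\infty$. This has three consequences:

- $\psi\in C_c^\infty(\Omega)$;
- every circle centred on $\partial\Omega$ contains a zero of $\psi$;
- (F3) applies with an absolute constant.

Poincaré's inequality on circles gives $\|\psi\|_{B(x,r)}\lesssim r\|u\|_{B(x,r)}$ for $x\in\partial\Omega$. Take $r=3t$ and sum over a maximal $t$-separated subset of $\partial\Omega$. This gives $\|\psi\|_{\Omega_{2t}}\lesssim t\|u\|_{\Omega_{3t}}$.

With $\eta$ as above, the field $v=\nabla^\perp((1-\eta)\psi)$ lies in $V_0$ and vanishes on $\Omega_t$. Therefore $\beta_t(u)\lesssim t^{-1}\|u\|_{\Omega_{3t}}$. Now (4.1) and (H) prove (BL) with an absolute constant.

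Suppose next that $\Omega$ is bounded and finitely connected. A one-point component $\{x_0\}$ of the complement can be filled in without changing $V_0$ or $A$: multiply $\psi-\psi(x_0)$ by a logarithmic cut-off. The remaining components $K_j$ have positive diameters and positive mutual distances, so (F3) applies. Near $K_j$ the function $\psi$ equals a constant $c_j$. For $t<t_0(\Omega)$, apply the preceding argument to $\psi-c_j$ near each $K_j$. For $t\ge t_0$, use $\beta_t(u)\le\|u\|/t$ and Poincaré's inequality.

**Case (c).** Let $U\in H^1(\mathbb R^d;\mathbb C^d)$ extend $u$, with $\|U\|_{H^1}\lesssim\|u\|_{1,1}$. Let $U_t=\varrho_t*U$, where $\varrho_t$ is a radial mollifier supported in $B(0,t)$.

Put $\delta_D=\operatorname{dist}(\cdot,D)$. Let $0\le\eta\le1$ be smooth, with $\eta=1$ on $\{\delta_D<t\}$, $\eta=0$ on $\{\delta_D\ge2t\}$ and $|\nabla\eta|\lesssim1/t$. If $D=\emptyset$, take $\eta=0$.

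The field $v^0=(1-\eta)U_t$ lies in $H_D^1$ and is divergence-free on $\Omega\setminus\Omega_{2t}$. Lemma 4.2 gives
$$\beta_t(u)\lesssim t^{-1}\|U-U_t\|+t^{-1}\|u\|_{\Omega\cap\{\delta_D<2t\}}+\|\varrho_t*\nabla U\|_{\Omega_{2t}}.$$
Each of the three terms has norm $\lesssim\|u\|_{1,1}$ in $L^2((0,1),dt/t)$.

- For the first, use Plancherel's theorem and $|1-\hat\varrho(\xi)|\lesssim\min(|\xi|^2,1)$.
- For the second, use the analogue of (4.1) and Hardy's inequality $\|u/\delta_D\|\lesssim\|u\|_{1,1}$ on $H^1_D$. This holds for Ahlfors $(d-1)$-regular $D$ on bounded Lipschitz domains [EHR, Theorem 3.2].
- For the third, use Carleson's embedding theorem. The measure $1_{\Omega_{2t}}(x)\,dx\,dt/t$ on $\{t<1\}$ is a Carleson measure, because $|\Omega_{2t}\cap B(x,r)|\lesssim tr^{d-1}$ for $t\le r$.

This proves Theorem A. ∎

**Remark 4.3.** Omit the divergence constraint, the trace term in $\mu_B$ and all Bogovskiĭ corrections from Section 3. Replace Theorem HT by the whole-space theorem for elliptic systems [AHMT]. The same proof then gives Theorem C for elliptic systems. For the form domain $H_0^1(\Omega)$, the choice $v=(1-\eta)u$ and (4.1) verify (BL) from (H) alone. Thus elliptic systems with Dirichlet conditions satisfy (K) on every open set that satisfies (H).

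## 5. Proof of Theorem B

In this section $m=0$ and $V=V_0$.

### 5.1. A necessary condition

**Lemma 5.1.** *If (K) holds, there is $C$ such that, for all $u\in V$, all $N$ and all $0<t_0<\dots<t_N$,*
$$\sum_{k=1}^N\|\nabla(R_{t_k}-R_{t_{k-1}})u\|^2\le C\|\nabla u\|^2.\tag{5.1}$$

*Proof.* For any choice of signs, put $g(\zeta)=\sum_k\pm\big((1+t_k^2\zeta)^{-1}-(1+t_{k-1}^2\zeta)^{-1}\big)$. For $\operatorname{Re}\zeta>0$,
$$|g(\zeta)|\le\int_0^\infty\frac{|\zeta|\,ds}{|1+s\zeta|^2}\le\frac\pi2.$$
By (K) and (F1), $\|\nabla g(A)u\|\simeq\|g(A)A^{1/2}u\|\lesssim\|\nabla u\|$. Square this and average over the signs. ∎

We first violate a discrete version of (5.1) on a network, and then build the network from pipes.

### 5.2. The network

Fix $n\ge1$. Start with one oriented edge, a *resistor*, labelled by the empty word. In one step, replace every resistor $\omega:\mathsf a\to\mathsf b$ by a Wheatstone bridge. The bridge has two new vertices $\mathsf p,\mathsf q$, four resistors
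$$\omega1:\mathsf a\to\mathsf p,\qquad\omega2:\mathsf a\to\mathsf q,\qquad\omega3:\mathsf p\to\mathsf b,\qquad\omega4:\mathsf q\to\mathsf b,$$
and one *inductor* $\mathsf p\to\mathsf q$, which inherits the label $\omega$.

After $n+1$ steps we have a connected planar graph $\Gamma$. Its resistors form the set $X=\{1,2,3,4\}^{n+1}$. Its inductors are the words of length $|\omega|\le n$. Let $\Gamma_\omega$ be the subnetwork that has replaced the resistor $\omega$.

Let $\mathcal F$ be the space of circulations, that is, complex functions on the edges that satisfy Kirchhoff's law at every vertex. No two inductors share a vertex, so a circulation is determined by its values on $X$. We regard $\mathcal F$ as a subspace of $L^2(X)$ with the uniform probability measure, and write $\langle\cdot,\cdot\rangle$ and $|\cdot|_X$ for the inner product and norm.

Put $\sigma_1=\sigma_4=1$ and $\sigma_2=\sigma_3=-1$. For $|\omega|\le n$ define the Haar function $h_\omega$ on $X$ by $h_\omega(e)=\sigma_i$ if $e$ begins with $\omega i$, and $h_\omega(e)=0$ if $e$ does not begin with $\omega$. These functions are pairwise orthogonal, and $|h_\omega|_X^2=4^{-|\omega|}$. We claim that
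$$h_\omega\in\mathcal F,\qquad\langle f,h_\omega\rangle=c_\omega f_\omega\quad(f\in\mathcal F),\tag{5.2}$$
where $c_\omega>0$ and $f_\omega$ is the value of $f$ on the inductor $\omega$.

For the first claim, consider the function equal to $1$ on the resistors of $\Gamma_{\omega i}$ and $0$ on its inductors. It satisfies Kirchhoff's law at the inner vertices and carries the flux $2^{n-|\omega|}$ between the two terminals. So $h_\omega$ becomes a circulation when it is given the value $2^{n+1-|\omega|}$ on the inductor $\omega$ and $0$ on the other inductors.

For the second claim, let $F_i$ be the flux of $f$ through $\Gamma_{\omega i}$. There is a function on the vertices that increases by $1$ along each resistor and is constant along each inductor. Summation by parts against it shows that the sum of $f$ over the resistors of $\Gamma_{\omega i}$ is $2^{n-|\omega|}F_i$. Kirchhoff's law at $\mathsf p$ and $\mathsf q$ gives $F_1-F_3=F_4-F_2=f_\omega$. Hence $\sum\sigma_iF_i=2f_\omega$, which proves (5.2).

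List the inductors as $\omega_1,\dots,\omega_N$ by the following recursive rule. Among the words beginning with $\omega$, first list those beginning with $\omega1$ or $\omega4$, then $\omega$ itself, and then those beginning with $\omega2$ or $\omega3$. For $0\le k\le N$ put
$$\mathcal F_k=\{g\in\mathcal F:g_{\omega_j}=0\text{ for }j>k\}=\mathcal F\cap\{h_{\omega_j}:j>k\}^\perp .$$
Set
$$f=\sum_{|\omega|<n}h_\omega,\qquad b=\sum_{|\omega|=n}h_\omega .$$
Then $|f|_X^2=n$, and $b$ takes the values $\pm1$. For complex $|z|<1$, define $g_k(z)\in\mathcal F_k$ by
$$\langle(1+zb)(f-g_k(z)),h\rangle=0\qquad(h\in\mathcal F_k).\tag{5.3}$$
By coercivity, $g_k(z)$ exists, is unique and is holomorphic in $z$.

**Lemma 5.2.** *There is $z$ with $|z|=\epsilon$ such that*
$$\sum_{k=1}^N|g_k(z)-g_{k-1}(z)|_X^2\ge\frac{\epsilon^2n}4\,|f|_X^2 .$$

*Proof.* At $z=0$, the difference $f-g_k(0)$ is the sum of the $h_{\omega_j}$ with $j>k$ and $|\omega_j|<n$.

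Suppose that $|\omega_k|=n$. On the support of $h_{\omega_k}$, only prefixes of $\omega_k$ contribute to this sum. A prefix is listed after $\omega_k$ exactly when the next letter of $\omega_k$ is $1$ or $4$, and then its Haar function equals $1$ on that support. So $f-g_k(0)$ is equal there to $S_k$, the number of letters $1$ and $4$ in $\omega_k$.

Differentiating (5.3) at $z=0$ gives
$$\langle g_k'(0),h_{\omega_k}\rangle=\langle b(f-g_k(0)),h_{\omega_k}\rangle=S_k\,|h_{\omega_k}|_X^2 .$$
On the other hand, $g'_{k-1}(0)\in\mathcal F_{k-1}$ is orthogonal to $h_{\omega_k}$. Since $S_k$ has mean $n/2$ over the words of length $n$,
$$\sum_k|g_k'(0)-g_{k-1}'(0)|_X^2\ge4^{-n}\sum_{|\omega_k|=n}S_k^2\ge\frac{n^2}4 .$$
Parseval's identity on the circle $|z|=\epsilon$ finishes the proof. ∎

Fix this $z$ and write $g_k=g_k(z)$.

### 5.3. Realization by pipes

**The domain.** Every finite planar graph is a minor of the square grid. So there is a finite subgraph $\tilde\Gamma$ of the grid $10\mathbb Z^2\times\{0\}\subset\mathbb R^d$ in which the vertices of $\Gamma$ are represented by disjoint trees, and the edges of $\Gamma$ by single grid edges between these trees. At one leftmost vertex, enlarge its tree by an extra grid edge pointing to the left.

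Let $G^0$ be the open $\ell^\infty$-neighbourhood of $\tilde\Gamma$ of radius $1$. Its leftmost face is an open $(d-1)$-cube, which we call the *door*.

For each edge $e$ of $\Gamma$, use coordinates $(s,y)\in\mathbb R\times\mathbb R^{d-1}$ centred at its midpoint, with $s$ increasing along $e$. Let $P_e=[-3,3]\times(-1,1)^{d-1}$. The components of $G^0\setminus\bigcup P_e$ are Lipschitz domains, one for each vertex of $\Gamma$. We call them *rooms*.

Choose exponents
$$1-\frac1{4(d-1)}=\alpha_0<\alpha_1<\dots<\alpha_{N+1}<1-\frac1{4(d+1)}.$$
For a small parameter $w>0$ set
$$(\ell_e,w_e)=(w^{1/4},w)\ \text{ for resistors},\qquad(\ell_e,w_e)=(1,w^{\alpha_k})\ \text{ for }e=\omega_k .$$
From each $P_e$ remove the *plug* $\{|s|\le\ell_e,\ |y|\ge w_e\}$. This leaves the *throat* $\{|s|\le\ell_e,\ |y|<w_e\}$. The result is a bounded Lipschitz domain $G$.

Define $\mu=1+zb(e)$ in the throat of each resistor $e$, and $\mu=1$ elsewhere in $G$.

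**Proposition 5.3.** *If $w$ is small enough, there are $0\ne u\in V_0(G)$ and $0<t_0<\dots<t_N$ with the following property. Let $\Omega\supset G$ be any open set such that $\Omega\cap\partial G$ lies in the door. Extend $\mu$ to a scalar function on $\Omega$ with $|\mu-1|\le1/2$. Then the resolvents on $\Omega$ satisfy*
$$\sum_{k=1}^N\|\nabla(R_{t_k}-R_{t_{k-1}})u\|^2\ge\frac{\epsilon^2n}8\|\nabla u\|^2 .$$

*Proof.* We let $w\to0$. Constants and $o(\cdot)$ terms may depend on $n$, but not on $\Omega$ or on the extension of $\mu$. Let $\theta(y)=c_d(1-|y|^2)_+$, normalized so that $\int\theta=1$. Put
$$L_k=w^{-(d-1)\alpha_k},\qquad M=4^{n+2}(d-1)c_d\,w^{-d-3/4}.$$
Then $L_0=w^{5/4-d}\to\infty$ and $L_k=o(L_{k+1})$.

*Step 1: from fields to circulations.* For a divergence-free test field $v$ on $\Omega$, let $\Phi_e(v)$ be its flux through the throat of $e$. It does not depend on the cross-section. The divergence theorem gives Kirchhoff's law at every vertex except possibly the one whose room has the door. The law then holds there too, since the net outflows of all vertices sum to zero.

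By density we obtain a map $\Phi:V\to\mathcal F$. The Cauchy–Schwarz inequality in the throat of $\omega_j$ gives
$$|\Phi_{\omega_j}(v)|^2\lesssim\|v\|^2/L_j.\tag{5.4}$$

*Step 2: from circulations to fields.* Let $\vartheta(\tau)=3\tau^2-2\tau^3$ on $[0,1]$, extended by $0$ to the left and by $1$ to the right. On $P_e$ define
$$\rho(s)=w_e+(1-w_e)\,\vartheta(|s|-\ell_e),\qquad U_e(s,y)=\rho^{1-d}\,\theta(y/\rho)\,\big(1,\ \rho'y/\rho\big).$$
Direct differentiation shows that $U_e$ is divergence-free. It is Lipschitz, has flux $1$, and vanishes for $|y|\ge\rho$, in particular on the plug. Since $\rho'$ and $\rho''$ are bounded,
$$|U_e|\lesssim\rho^{1-d},\qquad|\nabla U_e|\lesssim\rho^{-d}.$$
Outside the throat we have $\rho\gtrsim w_e+(|s|-\ell_e)^2$. Integration gives the following upper bounds, up to constants:

| | in the throat | in the rest of $P_e$ |
|---|---|---|
| $\int\lvert U_e\rvert^2$ | $\ell_ew_e^{1-d}$ | $w_e^{3/2-d}$ |
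| $\int\lvert\nabla U_e\rvert^2$ | $\ell_ew_e^{-1-d}$ | $w_e^{-1/2-d}$ |

For $h\in\mathcal F$ put $Jh=h_eU_e$ on $P_e$. The values at $s=\pm3$ do not depend on $w$. Extended by zero, they define Lipschitz boundary data on each room, with zero total flux by Kirchhoff's law. By (F2), these data have divergence-free $H^1$ extensions to the rooms, linear in $h$ and independent of $w$.

The resulting field $Jh$ is divergence-free and lies in $H^1_0(G)$. Hence $Jh\in V_0(G)$ by (F2). The first row of the table gives
$$\|Jh\|^2\lesssim L_k|h|_X^2\qquad(h\in\mathcal F_k).\tag{5.5}$$
Since $(d+1)\alpha_k<d+3/4$, the second row shows that the integral of $|\nabla Jh|^2$ outside the resistor throats is $o(M)|h|_X^2$.

In a resistor throat, $U_e$ is a Poiseuille flow. Its only nonzero component is axial, is independent of $s$, and has Laplacian $-2(d-1)c_dw^{-d-1}$. Integration by parts in $y$ gives
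$$\int_{\text{throat of }e}\nabla U_e\cdot\overline{\nabla v}=4^{-n-1}M\,\overline{\Phi_e(v)}\qquad(v\in V).$$
Summing over the resistors, we obtain for $h\in\mathcal F$ and $v\in V$
$$a(Jh,v)=M\langle(1+zb)h,\Phi v\rangle+o(\sqrt M)\,|h|_X\|\nabla v\|,\tag{5.6}$$
$$\|\nabla Jh\|^2=(1+o(1))M|h|_X^2.\tag{5.7}$$

*Step 3: the resolvents.* Put $u=Jf$. Define $t_0<\dots<t_N$ by $Mt_k^2=\sqrt{L_kL_{k+1}}$. We claim that
$$\|\nabla(u-R_{t_k}u-Jg_k)\|=o(\sqrt M).\tag{5.8}$$
Write $t=t_k$. By (2.2), for $v\in V$,
$$a_t(u-R_tu-Jg_k,v)=a(J(f-g_k),v)-t^{-2}(Jg_k,v).$$
By (5.5), the last term is at most
$$C\sqrt M\,\Big(\frac{L_k}{Mt^2}\Big)^{1/2}[v]_t=o(\sqrt M)[v]_t .$$

By (5.3), the functional $h\mapsto\langle(1+zb)(f-g_k),h\rangle$ vanishes on $\mathcal F_k$. On the finite-dimensional space $\mathcal F$ it is therefore bounded by $C\sum_{j>k}|h_{\omega_j}|$, where $h_{\omega_j}$ here denotes the value of $h$ on the inductor $\omega_j$. So (5.4) and (5.6) give
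$$|a(J(f-g_k),v)|\le C\sqrt M\,\Big(\frac{Mt^2}{L_{k+1}}\Big)^{1/2}t^{-1}\|v\|+o(\sqrt M)\|\nabla v\|=o(\sqrt M)[v]_t .$$
The second part of (2.2) now proves (5.8).

By (5.7) and (5.8),
$$\frac{\sum_k\|\nabla(R_{t_k}-R_{t_{k-1}})u\|^2}{\|\nabla u\|^2}\longrightarrow\frac{\sum_k|g_k-g_{k-1}|_X^2}{|f|_X^2}.$$
Lemma 5.2 completes the proof. ∎

### 5.4. The counterexample

**Construction.** Proposition 5.3 is invariant under translations and dilations. For each $n\ge1$, take the domain it provides and shrink it to a domain
$$G_n\subset\{x_1>0\}\cap B(p_n,2^{-n}/10),\qquad p_n=(0,2^{-n},0,\dots,0),$$
whose door lies in $\{x_1=0\}$. These balls are disjoint.

Let $\Omega$ be the union of the box $(-1,0)\times(-1,1)^{d-1}$, all the $G_n$, and their doors. It is bounded, open and connected. Put $\mu=1$ on the box, and use the coefficient constructed above on each $G_n$. Then $|\mu-1|\le\epsilon$.

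Proposition 5.3 applies for every $n$, so (5.1) holds for no constant $C$. By Lemma 5.1, (K) fails.

**Neither inclusion holds.** By Poincaré's inequality, $A$ is invertible. Since $\mu$ is scalar, $A^*u=\overline{A\bar u}$. So either inclusion for $A$ implies the same inclusion for $A^*$, and the closed graph theorem gives the corresponding estimates.

If $V\subset D(A^{1/2})$, the reduction in Section 2 gives (K), a contradiction. If $D(A^{1/2})\subset V$, then for $u\in D(A)$ and $g\in H$,
$$|(A^{1/2}u,g)|=|a(u,(A^*)^{-1/2}g)|\lesssim\|\nabla u\|\,\|g\|.$$
This implies $V\subset D(A^{1/2})$, which we have just excluded.

**Hardy's inequality.** We check the hypothesis of (F3). Let $x\in\partial\Omega$ and $r>0$. It suffices that $B(x,r)\setminus\Omega$ has volume $\gtrsim r^d$ or contains a flat $(d-1)$-disc of radius $\gtrsim r$. If $x_1<0$, the exterior of the box gives the volume bound. Suppose that $x_1\ge0$.

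- If $B(x,r)$ meets at least two of the balls $B(p_n,2^{-n}/10)$, then each ball it meets has radius less than $0.6r$. So the part of $B(x,r)$ where the first coordinate exceeds $0.6r$ lies outside $\Omega$.
- Otherwise at most one $G_n$ is involved. If $r$ is large compared with its mesh size, the gaps of the thickened grid fill a fixed proportion of $B(x,r)$.
- If $r$ is at most a fixed multiple of the mesh size, then $x$ lies either on a wall of the unplugged domain or on a plug. A wall gives the volume bound. For a plug, its cross-section through $x$ provides the disc.

All these constants depend only on $d$. Hence (H) holds with $m=0$, and Theorem B is proved. ∎

Theorem B shows that uniformity cannot be dropped from Theorem A(a). We leave open whether (H) can be dropped there, and whether (K) holds on all John domains.
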